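# Gradient estimates and sharp isoperimetry under the curvature-dimension condition alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every CD(K,N) space, $p$-harmonic functions are locally Lipschitz and satisfy the Cheng–Yau estimate, and the nonlinear heat flow contracts Lipschitz constants at the sharp rate. For $K>0$, the sharp Gaussian and Lévy–Gromov isoperimetric inequalities hold on every CD(K,∞) and CD(K,N) space, respectively. We assume neither infinitesimal Hilbertianity nor any non-branching condition. The main tool is a two-sided version of the JKO and five gradients argument of Caillet and Santambrogio.

## 1. Results

Let $(X,d,m)$ be a complete separable metric measure space, with $m$ of full support and finite on bounded sets. The conditions CD(K,N), $1<N<\infty$, and CD(K,∞) are those of Sturm [St]; see also [V].

We write $|Du|$ for the minimal weak upper gradient, $\operatorname{lip}u$ for the slope and $\operatorname{Lip}u$ for the Lipschitz constant. Put $d_A=d(\cdot,A)$, $A^r=\{d_A<r\}$ and $\|u\|_{p,B}=(m(B)^{-1}\int_B|u|^p)^{1/p}$. Integrals are against $m$ unless indicated.

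A function $u\in W^{1,p}_{loc}(\Omega)$ *solves* $-\Delta_pu=f$ in the open set $\Omega$ if
$$\frac1p\int\big(|D(u-\psi)|^p-|Du|^p\big)+\int f\psi\ge0$$
for all bounded $\psi\in W^{1,p}(X)$ with bounded support contained in $\Omega$. It is *$p$-harmonic* if $f=0$.

**Theorem A.** Let $X$ be CD(K,N), $1<p<\infty$ and $N<q<\infty$. Every solution of $-\Delta_pu=f\in L^q_{loc}(\Omega)$ has a locally Lipschitz representative. If $\overline B_{3R}\subset\Omega$, then
$$\operatorname{Lip}(u|_{B_R})\le C\Big(R^{-1}\|u\|_{p,B_{3R}}+\big(R\|f\|_{q,B_{3R}}\big)^{1/(p-1)}\Big),$$
where $C$ depends only on $N,p,q$ and an upper bound for $K^-R^2$. A positive $p$-harmonic function on $B_{2R}$ satisfies
$$\operatorname{lip}\log u\le C(N,p)\big(R^{-1}+\sqrt{K^-}\big)\quad\text{on }B_R.$$

**Theorem B.** Let $X$ be CD(K,N), or CD(K,∞) with $m(X)<\infty$. Let $P_t$ be the $L^2$ gradient flow of $\frac12\int|Du|^2$, which is in general nonlinear. Then
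$$\operatorname{Lip}(P_tg)\le e^{-Kt}\operatorname{Lip}g\quad\text{for every Lipschitz }g\in L^2.$$

**Theorem C.** Let $m(X)=1$, let $A$ be a Borel set with $0<m(A)<1$, and let $r>0$.

1. If $X$ is CD(1,∞), then $m(A^r)\ge\Phi(\Phi^{-1}(m(A))+r)$, where $\Phi$ is the standard Gaussian distribution function.
2. If $X$ is CD(N−1,N), then $m(A^r)\ge\mathsf F(\min\{\mathsf F^{-1}(m(A))+r,\pi\})$, where $\mathsf F(t)=\int_0^t\sin^{N-1}\big/\int_0^\pi\sin^{N-1}$.

Scaling extends Theorem C to every $K>0$. The one-dimensional model spaces show that Theorem C and the dimension-free rate in Theorem B are sharp. Theorem A cannot be improved to differentiability: on the CD(0,2) space $(\mathbb R^2,\ell^1)$, the function $x_1+|x_2|$ is $p$-harmonic by Jensen's inequality.

### Best previous results

To my knowledge, each of these conclusions was previously known only under additional structure.

* **Elliptic estimates.** The Riemannian results are due to Cheng–Yau [CY] and Wang–Zhang [WZ]. On RCD(K,N) spaces, Jiang [J] treated $p=2$. After partial results of Benatti–Violo [BV], Schulz–Violo [SV] treated all $p$. On smooth Finsler manifolds, Xia [X] proved a Cheng–Yau estimate whose constant depends on the uniform convexity and smoothness of the norms. On general CD(K,N) spaces, the known regularity was Hölder continuity [KS, R].
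* **Heat flow.** The estimate was known on RCD spaces [AGS2] and in smooth Finsler settings [OS2, O]. The RCD proof uses Wasserstein contraction, which already fails in non-Euclidean Minkowski spaces [OS1].
* **Isoperimetry.** The smooth results are due to Gromov [G] and Bakry–Ledoux [BL]. Part 1 was known for RCD spaces [AM] and smooth Finsler manifolds [O]. Cavalletti–Mondino [CM] proved part 2 for *essentially non-branching* spaces. In 2026, Fathi–Violo [FV] still record even the sharp Sobolev inequality as known only under that hypothesis.

### Method

Caillet and Santambrogio [CS], building on [DMSV, DS], combine the optimality condition of a JKO step with the five gradients inequality. This preserves Lipschitz bounds for $\log\varrho$ without using linearity. They then reach other moduli of continuity through Lipschitz approximation.

We let both marginals of the JKO step vary. The quadratic five gradients inequality then follows from CD(K,∞) and acts as a doubling-of-variables maximum principle (§§3–4). From it we derive a five gradients inequality for the cost $d$ (§5). Applied to best Lipschitz approximations, this gives Theorem A (§6). The maximum principle also gives the Gaussian inequality (§7).

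Section 8 is logically independent. It uses an analogous two-sided variational problem for the cost $\mathbf 1_{\{d\ge r\}}$, and applies the curvature inequality without differentiating it.

## 2. Preliminaries

We use the following standard facts.

**Curvature** [St, V]. Under CD(K,∞), any two measures in $\mathcal P_2(X)$ of finite entropy are joined by a $W_2$-geodesic with
$$\operatorname{Ent}\mu_t\le(1-t)\operatorname{Ent}\mu_0+t\operatorname{Ent}\mu_1-\tfrac K2t(1-t)W_2^2(\mu_0,\mu_1).\tag{1}$$
Every $W_2$-geodesic is induced by a random geodesic whose endpoints are optimally coupled. A CD(K,N) space is proper and geodesic, and satisfies CD(K,∞) and the Bishop–Gromov inequality.

**Calculus** [AGS1, BB]. Minimal weak upper gradients are local and lower semicontinuous. For $\Psi\in C^1$,
$$|D\Psi(u_1,\dots,u_k)|\le\sum_i|\partial_i\Psi|\,|Du_i|.$$
For Lipschitz $h$, each one-sided slope bounds $|Dh|$ a.e. If $v\in W^{1,2}$ and $|v|\le H$, there are Lipschitz $v_j\to v$ a.e. with
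$$|v_j|\le H,\qquad(\operatorname{lip}v_j-|Dv|)^+\to0\ \text{ in }L^2.\tag{2}$$

**Finite dimension** [R, Ch, HK, BB]. CD(K,N) spaces are locally doubling and support a local $(1,1)$-Poincaré inequality. Hence Lipschitz functions are dense in $W^{1,p}$, and $|Dh|=\operatorname{lip}h$ a.e. for Lipschitz $h$ and every $p>1$. With primes denoting conjugate exponents,
$$\|v\|_{N',B_r}\le C(N,K^-r^2)\,\big\||v|+r|Dv|\big\|_{1,B_r}.\tag{3}$$

**Lemma 1.** Let $u$ solve $-\Delta_pu=f$ and put $a=|Du|$. Let $h$ be Lipschitz, and let $w\ge0$ be Lipschitz with bounded support in $\Omega$. Let $\eta\in C^1$ be nondecreasing, with $\eta,\eta'$ bounded. Evaluating $\eta,\eta'$ at $u-h$, we have
$$\int w\eta'\,a^{p-1}(a-|Dh|)\le\int|\eta|\,a^{p-1}|Dw|+\int f\eta w.\tag{4}$$

*Proof.* Test with $\psi=tw\,\eta(u-h)$. For small $t>0$,
$$|D(u-\psi)|\le(1-tw\eta')a+tw\eta'|Dh|+t|\eta||Dw|.$$
Insert this in the definition, divide by $t$ and let $t\downarrow0$. ∎

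By cutoff and truncation, (4) extends to the other choices of $w,\eta$ made below, for which all terms are integrable.

**Lemma 2.** In the setting of Theorem A, if $\overline B_r\subset\Omega$, then
$$\|u\|_{L^\infty(B_{r/2})}\le C\|u\|_{p,B_r}+C\big(r^p\|f\|_{q,B_r}\big)^{1/(p-1)}.$$

*Proof.* This is De Giorgi's argument. By scaling, take $r=1$, $m(B_1)=1$ and $\|f\|_{q,B_1}\le1$. It suffices to prove $u\le1$ on $B_{1/2}$ when $\|u\|_{p,B_1}$ is small. Put
$$k_j=1-2^{-j},\qquad r_j=\tfrac12+2^{-j-1},\qquad Y_j=\int_{B_{r_j}}(u-k_j)_+^p.$$
Let $\zeta$ be a standard cutoff between $B_{r_{j+1}}$ and $B_{r_j}$. Set $y=\zeta(u-k_{j+1})_+$, $\chi=pN'$ and $\theta=m(y>0)\le2^{p(j+1)}Y_j$.

Use (3) for $y^p$, and (4) with $h=0$, $w=\zeta^p$ and $\eta(t)=(t-k_{j+1})_+$. With Hölder's inequality this gives
$$\|y\|_\chi^p\le C^{j+1}Y_j+C\|y\|_\chi\,\theta^{1/q'-1/\chi}.$$
By Young's inequality,
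$$Y_{j+1}\le\theta^{1/N}\|y\|_\chi^p\le C^{j+1}\big(Y_j^{1+1/N}+Y_j^{e}\big),\qquad e=\tfrac1N+p'\big(\tfrac1{q'}-\tfrac1\chi\big).$$
Since $q>N$, we have $e>1$. Thus $Y_j\to0$ if $Y_0$ is small. ∎

## 3. A two-sided JKO step

**Lemma 3.** Let $X$ be CD(K,∞), and let $V$ be Lipschitz with $\mathfrak n=e^{-V}m\in\mathcal P_2(X)$. Let $v$ be Lipschitz with $|v|\le H$, and let $s,\varepsilon>0$. Put
$$b=\frac{d(x,y)}s,\qquad b_0=2\sqrt{H/s},\qquad\Gamma_v(x,y)=v(x)-v(y)-\frac{sb^2}2.$$
There are Lipschitz functions $\varphi,\psi:X\to[-H,H]$, probability measures
$$\mu=Z^{-1}e^{(v-\varphi)/\varepsilon}\mathfrak n,\qquad\nu=Z^{-1}e^{(\psi-v)/\varepsilon}\mathfrak n,$$
and a coupling $\pi$ of $\mu,\nu$ such that
$$|D\varphi|(x),\ |D\psi|(y)\le b\le b_0\quad\pi\text{-a.e.},\tag{5}$$
$$\int\Gamma_v\,d\pi\ge\varepsilon\log\iint e^{\Gamma_v/\varepsilon}\,d\mathfrak n\,d\mathfrak n,\tag{6}$$
$$\int b\big(2b-\operatorname{lip}v(x)-\operatorname{lip}v(y)\big)d\pi\le-\varepsilon Ks\int b^2d\pi+\varepsilon b_0\int\operatorname{lip}V\,d(\mu+\nu).\tag{7}$$

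*Proof.* Let $c=d^2/2s$. Minimize
$$\int\big(e^{(v-\varphi)/\varepsilon}+e^{(\psi-v)/\varepsilon}\big)\,d\mathfrak n$$
over bounded continuous pairs with $\varphi(x)-\psi(y)\le c(x,y)$. The constraint implies $\varphi\le\psi$.

Truncating both functions to $[-H,H]$ preserves the constraint and does not increase the integrand. Indeed, where $\varphi\le H$ and $\psi\ge-H$, neither term increases. Where $\varphi>H$, the integrand is at least $2\cosh((\varphi-v)/\varepsilon)\ge2\cosh((H-v)/\varepsilon)$. The case $\psi<-H$ is symmetric.

Next replace $\varphi$ by $\inf_y(\psi(y)+c(\cdot,y))$, and then $\psi$ by $\sup_x(\varphi(x)-c(x,\cdot))$. This does not increase the functional. The new functions take values in $[-H,H]$. They are $b_0$-Lipschitz, because $c$ can be replaced by $\min(c,2H)$ in these formulas. A minimizer therefore exists, by pointwise compactness and dominated convergence.

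Adding a common constant to $\varphi,\psi$ shows that both exponentials have the same integral $Z$. Convex variations show that $(\varphi,\psi)$ maximizes $\int\varphi\,d\mu-\int\psi\,d\nu$ under the constraint. By Kantorovich duality, every optimal coupling of $\mu,\nu$ is concentrated on $\{\varphi(x)-\psi(y)=c(x,y)\}$.

Take a geodesic satisfying (1), induced by a random geodesic $\gamma$, and let $\pi$ be the law of $(\gamma_0,\gamma_1)$. On the contact set $c\le2H$, so $b\le b_0$. There the constraint also bounds the ascending slope of $\varphi$ at $x$, and the descending slope of $\psi$ at $y$, by $b$. This proves (5).

Relative entropies with respect to $\mathfrak n$ are nonnegative, so
$$\int\Gamma_v\,d\pi=\int(v-\varphi)\,d\mu+\int(\psi-v)\,d\nu\ge\varepsilon\log Z^2.$$
The constraint gives $Z^2\ge\iint e^{\Gamma_v/\varepsilon}d\mathfrak n\,d\mathfrak n$, proving (6).

Finally, nonnegativity of the entropy of $\mu_t$ relative to $\mu$ gives
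$$\varepsilon(\operatorname{Ent}\mu_t-\operatorname{Ent}\mu)\ge\int(v-\varphi-\varepsilon V)\,d(\mu_t-\mu).$$
By the constraint, $\varphi(\gamma_0)-\varphi(\gamma_t)\ge(2t-t^2)sb^2/2$. Fatou's lemma yields
$$\liminf_{t\downarrow0}\frac\varepsilon t(\operatorname{Ent}\mu_t-\operatorname{Ent}\mu)\ge s\int b\big(b-\operatorname{lip}v(x)-\varepsilon\operatorname{lip}V(x)\big)d\pi.$$
The same estimate holds at the other endpoint, with $y$ in place of $x$. By (1), the sum of the two left sides is at most $-\varepsilon Ks^2\int b^2d\pi$. This proves (7). ∎

## 4. A maximum principle and Theorem B

**Proposition 4.** Let $X$ be CD(K,∞), $\tau>0$, $1+2K\tau>0$ and $\kappa\in\{0,1\}$. Let $g$ be bounded and $L$-Lipschitz. Suppose $v\in W^{1,2}\cap L^\infty$ satisfies (4) on $X$, with $p=2$ and
$$f=(g-v)/\tau-\kappa v|Dv|^2.$$
Assume either that $m(X)<\infty$, or that $X$ is CD(K,N) and $v$ tends essentially to $0$ at infinity. Then $v$ has a $\Lambda$-Lipschitz representative, where
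$$\Lambda^2=\sup_{b\ge0}\Big(\frac{2Lb-2K\tau b^2}{1+\kappa\tau b^2}-b^2\Big).$$

*Proof.* Let $X_0$ be the full-measure set of points $x$ for which $(x,v(x))$ lies in the support of $(\mathrm{id},v)_\#m$. Fix $s>0$ and let $S=\operatorname{ess\,sup}_{m\otimes m}\Gamma_v$. Then $\Gamma_v\le S$ on $X_0\times X_0$. It suffices to prove $S\le s\Lambda^2/2$, since optimizing in $s$ then gives $v(x)-v(y)\le\Lambda d(x,y)$ on $X_0$.

Suppose $S>s\Lambda^2/2$, and fix $o\in X$. Choose $V$, up to a normalizing constant, as follows.

* If $m(X)<\infty$, take $V=\lambda d_o$, with $\lambda>0$ arbitrarily small.
* Otherwise, decay of $v$ gives a ball $B_R(o)$ containing both points of every pair in $X_0^2$ with $\Gamma_v>S/2$. Take $V=\lambda(d_o-R)^+$, with $\lambda$ large enough that $\mathfrak n\in\mathcal P_2$.

Fix a small $\varepsilon$ and apply Lemma 3 to the functions $v_j$ of (2). The resulting densities with respect to $\mathfrak n$ are at most $e^{4H/\varepsilon}$, uniformly in $j$. Thus replacing $v_j$ by $v$ and $\operatorname{lip}v_j$ by $a=|Dv|$ in the inequalities below costs $o(1)$ as $j\to\infty$. Choose $j=j(\varepsilon)$ so that these errors are at most $\varepsilon^2$. By (6),
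$$\int|\Gamma_v-S|\,d\pi\to0\quad\text{as }\varepsilon\to0.\tag{8}$$

Use (4) with $w=e^{-V}/Z$, first for $(h,\eta)=(\varphi,\varepsilon e^{t/\varepsilon})$ and then for $(h,\eta)=(\psi,-\varepsilon e^{-t/\varepsilon})$. Add both inequalities to (7) and use (5). The left sides combine into
$$Q=\int\big[(a(x)-b)^2+(a(y)-b)^2\big]d\pi,$$
and we obtain
$$Q\le\varepsilon\int\big(f(x)-f(y)-Ksb^2\big)d\pi+\varepsilon\int(a+b_0)\operatorname{lip}V\,d(\mu+\nu)+C\varepsilon^2.$$
Here $C$ is independent of $\varepsilon$. Replacing $a(x)$ and $a(y)$ by $b$ on the right, including inside $f$, costs at most $C\varepsilon(Q+\sqrt Q)\le Q+C'\varepsilon^2$. Since $g(x)-g(y)\le Lsb$, it follows that
$$\int\big[(1+\kappa\tau b^2)(v(x)-v(y))-Lsb+K\tau sb^2\big]d\pi\le2\tau b_0\int\operatorname{lip}V\,d(\mu+\nu)+C\varepsilon.$$

The integrand on the left is at least $(1+\kappa\tau b^2)(\Gamma_v-s\Lambda^2/2)$. By (8), the left side has lower limit at least $S-s\Lambda^2/2>0$. For the first choice of $V$, the right side has upper limit at most $4\tau b_0\lambda$. For the second, it tends to $0$ by (8). Both cases give a contradiction. ∎

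Let $J_\tau g$ be the minimizer of $\frac12\int|Dv|^2+\frac1{2\tau}\int(v-g)^2$.

**Corollary 5.** Under the assumptions of Theorem B, there is $\tau_0>0$, independent of $g$, such that
$$\operatorname{Lip}(J_\tau g)\le(1+2K\tau)^{-1/2}\operatorname{Lip}g\qquad(0<\tau<\tau_0).$$

*Proof.* Let $L=\operatorname{Lip}g$; we may assume $L>0$. The truncations of $g$ between $\pm L(j-d_o)^+$ are $L$-Lipschitz and converge to $g$ in $L^2$. As $J_\tau$ is an $L^2$ contraction, we may assume that $g$ has bounded support. Then $v=J_\tau g$ is bounded, by truncation, and solves $-\Delta_2v=(g-v)/\tau$. Proposition 4 with $\kappa=0$ gives the claim, once we check decay in the CD(K,N) case.

By local doubling, $m(B_1(x))\ge ce^{-\lambda d_o(x)}$ for some $\lambda=\lambda(K,N)>0$. Use (4) with $h=0$, $\eta(t)=t$ and $w=\min(e^{2\lambda d_o},j)$. Young's inequality gives
$$(1-\tau\lambda^2)\int wv^2\le\int wvg.$$
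Hence $\int e^{2\lambda d_o}v^2<\infty$ if $\tau\lambda^2<1$. For fixed $\rho\le1$, this implies $\|v\|_{2,B_\rho(x)}\to0$ as $x\to\infty$. Lemma 2 bounds the essential upper limit of $|v|$ at infinity by $C\rho^2$. Let $\rho\to0$. ∎

**Theorem B** follows from the exponential formula $P_tg=\lim_jJ_{t/j}^{\,j}g$ in $L^2$ [Br]. ∎

## 5. A five gradients inequality for the cost $d$

The next proof adapts Brezis's criterion for invariant convex sets [Br].

**Proposition 6.** Let $X$ be CD(K,N), and let $F\in W^{1,p}(X)$ be bounded with compact support. Suppose $\varphi$ maximizes $\int F\varphi$ among 1-Lipschitz functions. Then
$$\int_{\{F\ne0\}}\big(|D(\varphi+F)|-1\big)\ge K\int F\varphi.\tag{9}$$

*Proof.* Adding constants to $\varphi$ shows $\int F=0$. By Kantorovich–Rubinstein duality, $F^+m$ and $F^-m$ have a coupling concentrated on $\{\varphi(x)-\varphi(y)=d(x,y)>0\}$. Since $X$ is geodesic, $|D\varphi|=\operatorname{lip}\varphi=1$ a.e. on $\{F\ne0\}$.

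Truncating far from $\operatorname{supp}F$, we may assume $\varphi$ has compact support. Let $v_\tau=J_\tau\varphi$. Varying $v_\tau$ towards a compactly supported Lipschitz function $y$ gives
$$\int|Dv_\tau|\big(|Dy|-|Dv_\tau|\big)\ge\frac1\tau\int(\varphi-v_\tau)(y-v_\tau).$$
As $|Dv_\tau|$ is bounded, this extends by density to $y=\varphi+F$. By Corollary 5, the right side is then at least
$$\frac1\tau\int F(\varphi-v_\tau)\ge\frac{1-(1+2K\tau)^{-1/2}}\tau\int F\varphi.$$

Minimality also gives $\int|Dv_\tau|^2+\tau^{-1}\int(v_\tau-\varphi)^2\le\int|D\varphi|^2$. So $v_\tau\to\varphi$ in $L^2$, and every weak limit of $|Dv_\tau|$ dominates $|D\varphi|$ while having no larger norm. Thus $|Dv_\tau|\to|D\varphi|$ strongly in $L^2$, with a uniform $L^\infty$ bound. Letting $\tau\to0$,
$$\int|D\varphi|\big(|D(\varphi+F)|-|D\varphi|\big)\ge K\int F\varphi.$$
By locality, this is (9). ∎

## 6. Proof of Theorem A

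Normalize $R=1$, $m(B_3)=1$ and $\|f\|_{q,B_3}\le1$. Put $\beta=1-N/q$. Constants depend only on $N,p,q$ and a bound for $K^-$.

**Lemma 7.** There is $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, $M=\delta^{10/\beta}$ and $1\le r\le2$. Suppose $|u-g|\le M$ a.e. on $B_r$ for some $(1-\delta)$-Lipschitz $g$. Then $|u-\varphi|\le M/2$ a.e. on $B_{r-\delta}$ for some 1-Lipschitz $\varphi$.

*Proof.* Put $\varepsilon=\delta M$, so that $\varepsilon\le\varepsilon^\beta\le\delta^{10}$. Let $\zeta$ be a $(2/\delta)$-Lipschitz cutoff, equal to $1$ on $B_{r-\delta/2}$ and to $0$ outside $B_r$. Set $k=\delta^{-2}$ and $w=\zeta^k$.

Choose $\varphi$ minimizing $\int\cosh((u-\varphi)/\varepsilon)\,w$ among 1-Lipschitz functions. By truncation between $g\pm M$ and Arzelà–Ascoli, there is a minimizer with $|\varphi-g|\le M$. Write
$$z=u-\varphi,\qquad E=\cosh(z/\varepsilon),\qquad a=|Du|.$$
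On $B_r$ we have $E\le e^{2/\delta}$.

**Step 1: curvature.** By optimality of $\varphi$, Proposition 6 applies to $F=t\varepsilon w\sinh(z/\varepsilon)$ for $t>0$. For small $t$,
$$|D(\varphi+F)|\le1+tEw(a-1)+t\varepsilon E|Dw|.$$
Also $0\le\int F\varphi\le2\int|F|$, since $\int F=0$. On $\{F=0\}$ we have $Ew(1-a)\le w$. Therefore
$$\int Ew(1-a)\le1+C\varepsilon\int E(w+|Dw|).\tag{10}$$

**Step 2: the equation.** The function $h=(1-\delta^4)\varphi+\delta^4g$ is $(1-\delta^5)$-Lipschitz, and $|h-\varphi|\le\delta^3\varepsilon$. Hence $\cosh((u-h)/\varepsilon)=\rho E$ with $|\rho-1|\le2\delta^3$. Inequality (4) with $\eta(t)=\varepsilon\sinh(t/\varepsilon)$ gives
$$\int Ew\,\rho a^{p-1}(a-1+\delta^5)\le2\varepsilon\int E\big(a^{p-1}|Dw|+|f|w\big).\tag{11}$$

When (10) and (11) are added, the factor multiplying $Ew$ on the left is
$$(a^{p-1}-1)(a-1)+(\rho-1)a^{p-1}(a-1)+\rho\delta^5a^{p-1}.$$
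For $a\in[\frac12,2]$ this is at least
$$c(a-1)^2-C\delta^3|a-1|+c\delta^5\ge c\delta^5-C'\delta^6.$$
For other $a\ge0$ it is at least $(c-2\delta^3)(1+a)^p$. So, for small $\delta$, the integral $I=\int E(1+a)^pw$ satisfies
$$c\delta^5I\le1+C\varepsilon\int E\big((1+a)^{p-1}|Dw|+w+|f|w\big).\tag{12}$$

**Step 3: absorption.** Cover $\overline B_2$ by balls $B$ of radius $\varepsilon$, centred in $\overline B_2$, with bounded overlap. Each has $m(B)\ge c\varepsilon^N$, so $\|f\|_{N,B}\le\|f\|_{q,B}\le C\varepsilon^{-N/q}$. Apply Hölder's inequality and (3) to $Ew$ on each ball, and sum:
$$\varepsilon\int|f|Ew\le C\varepsilon^\beta\int\big(Ew+\varepsilon|D(Ew)|\big)\le C\delta^{10}\Big(I+\varepsilon\int E|Dw|\Big).$$
Since $|Dw|\le2\delta^{-3}\zeta^{k-1}$, inequality (12) becomes
$$I\le C\delta^{-5}+C\delta^2\int E(1+a)^{p-1}\zeta^{k-1}.$$
Where $(1+a)\zeta\ge\frac12$, the last integrand is at most $2E(1+a)^pw$, and its contribution is absorbed. Elsewhere it is at most $e^{2/\delta}2^{1-k}\le1$, for $\delta$ small. Thus $I\le C\delta^{-5}$.

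**Step 4: the pointwise bound.** Let $x\in B_{r-\delta}$ and $B=B_\varepsilon(x)$. The mean of $e^{|z|/\varepsilon}$ on $B$ is at most $C\delta^{-5}\varepsilon^{-N}\le e^T$, where $T=(N+1)\log(1/\varepsilon)$. Using $(t-T)_+^p\le Ce^{t-T}$, we get $\|z\|_{p,B}\le\varepsilon(T+C)$.

Apply Lemma 2 to $u-\varphi(x)$ on $B$. Its source term is at most $C\varepsilon^{(p-N/q)/(p-1)}\le C\varepsilon$. Hence, a.e. on $B_{\varepsilon/2}(x)$,
$$|z|\le C\varepsilon\log(1/\varepsilon)\le CM\delta\log(1/\delta)\le M/2.\qquad∎$$

To prove Theorem A, put $M_j=2^{-j}M_*$ and $\delta'_j=M_j^{\beta/10}$. Choose the constant $M_*$ so small that $\sum_j\delta'_j\le\min(\delta_0,\frac12)$. By Lemma 2 and homogeneity, it suffices to bound $\operatorname{Lip}(u|_{B_1})$ when $|u|\le M_*$ on $B_2$.

Define $L_0=1$, $r_0=2$ and
$$L_{j+1}=L_j/(1-\delta'_j)\le2,\qquad r_{j+1}=r_j-\delta'_j\ge\tfrac32.$$
We claim there are $L_j$-Lipschitz functions $g_j$ with $|u-g_j|\le L_jM_j$ a.e. on $B_{r_j}$. Take $g_0=0$. For the inductive step, apply Lemma 7 to $u/L_{j+1}$ and $g_j/L_{j+1}$. Letting $j\to\infty$ shows that $u$ has a 2-Lipschitz representative on $B_{3/2}$.

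For the Cheng–Yau estimate, apply this bound around $x\in B_R$ at radius $\rho=c\min(R,1/\sqrt{K^-})$. The Harnack inequality [KS, BB] gives $\sup_{B_{3\rho}(x)}u\le C(N,p)u(x)$, so $\operatorname{lip}u(x)\le Cu(x)/\rho$. ∎

## 7. The Gaussian isoperimetric inequality

Let $X$ be CD(1,∞) with $m(X)=1$. We follow the semigroup strategy of [BL], with Proposition 4 in place of the Bochner inequality.

**Lemma 8.** If $G_0$ is bounded and $L_0$-Lipschitz, and $\Phi(c)=\int\Phi(G_0)$, then
$$\Phi'(c)\le\sqrt{1+L_0^2}\int\Phi'(G_0).$$

*Proof.* Let $|G_0|\le H$. Constants below depend only on $H$ and $L_0$. Given an $L$-Lipschitz $G$ with $|G|\le H$ and $0<L\le L_0$, minimize
$$\mathcal J(U)=\int\Big[\frac12|D\Phi(U)|^2+\frac1\tau\int_G^U(t-G)\Phi'(t)^2\,dt\Big]$$
over bounded $U\in W^{1,2}$.

A minimizer with $|U|\le H$ exists. By truncation, choose $|U_j|\le H$ with $\mathcal J(U_j)\le\inf\mathcal J+2^{-j}$. Locality gives $\mathcal J(U\vee U')+\mathcal J(U\wedge U')=\mathcal J(U)+\mathcal J(U')$. By induction and lower semicontinuity, $\mathcal J(\sup_{i\ge j}U_i)\le\inf\mathcal J+2^{1-j}$. Hence $U=\limsup_jU_j$ is a minimizer.

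Put $a=|DU|$ and perturb $\Phi(U)$ by $-tw\,\eta(U-h)/\Phi'(U)$. For small $t>0$, the new upper gradient is at most
$$\Phi'(U)a-\frac t{\Phi'(U)}\big[w\eta'(a-|Dh|)+w\eta Ua-|\eta||Dw|\big].$$
Thus $U$ satisfies (4) with $p=2$ and $f=(G-U)/\tau-Ua^2$.

Apply Proposition 4 with $K=\kappa=1$. Only $b=Lt$ with $t\in[0,2]$ matters in the supremum, where the expression equals
$$L^2\big[1-(t-1)^2-2\tau(t^2+L^2t^3)+O(\tau^2)\big].$$
So, for small $\tau$, the function $U$ is $L_+$-Lipschitz, with
$$L_+^2=L^2\big(1-2\tau(1+L^2)+C\tau^2\big)\le(1-\tau)L^2.\tag{13}$$

Perturbing $\Phi(U)$ by $t$ and by $tU$ gives
$$\int(G-U)\Phi'(U)=0,\qquad\int(G-U)U\Phi'(U)=\tau\int\Phi'(U)a^2.$$
Put $e=\int(G-U)^2$. Taylor's formula yields
$$\Big|\int\Phi(U)-\int\Phi(G)\Big|\le Ce,\qquad(1-\tau L^2)\int\Phi'(U)\le\int\Phi'(G)+Ce.$$
Together with (13), this gives
$$\sqrt{1+L_+^2}\int\Phi'(U)\le\sqrt{1+L^2}\int\Phi'(G)+C(e+\tau^2).$$
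Moreover, $\mathcal J(U)\le\mathcal J(G)$ implies
$$e\le C\tau\int\big(|D\Phi(G)|^2-|D\Phi(U)|^2\big).$$

Iterate $G\mapsto U$ from $G_0$ for $\lceil\tau^{-3/2}\rceil$ steps. The bounds on $e$ telescope, so the total error is $O(\sqrt\tau)$. By (13), the final Lipschitz constant tends to $0$ as $\tau\to0$. Along a subsequence, the final iterate therefore converges pointwise to a constant. The estimate for $\int\Phi$ identifies this constant as $c$, and the lemma follows. ∎

*Proof of Theorem C(1).* Let $G_t=L(t-\min(d_A,r))$. Lemma 8 gives
$$\frac d{dt}\,\Phi^{-1}\Big(\int\Phi(G_t)\Big)\ge\frac L{\sqrt{1+L^2}}.$$
Integrate over $[t_1,t_2]\subset(0,r)$. As $L\to\infty$, we have $\liminf\int\Phi(G_{t_1})\ge m(A)$ and $\limsup\int\Phi(G_{t_2})\le m(A^r)$. Finally let $t_1\downarrow0$ and $t_2\uparrow r$. ∎

## 8. The Lévy–Gromov inequality

Let $X$ be CD(N−1,N) with $m(X)=1$, and put $n=N-1$. Then $X$ is compact with diameter at most $\pi$. Shrinking $d$ slightly preserves the hypothesis, so by a limiting argument we may assume $\operatorname{diam}X<\pi$.

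We follow the outline of Gromov's proof [G], with an extremal pair of sets in place of a hypersurface of constant mean curvature. We also use Cavalletti's observation [Ca] that monotone transport along a 1-Lipschitz function is $W_2$-optimal.

For probability measures $\mu_i=\rho_im$, the CD condition provides an optimal coupling $\mathsf q$ and a geodesic $\mu_\theta=\rho_\theta m$ with
$$\int\rho_\theta^{1-1/N}\ge\int\Big[\tau_{1-\theta}(d(x,y))\,\rho_0(x)^{-1/N}+\tau_\theta(d(x,y))\,\rho_1(y)^{-1/N}\Big]d\mathsf q,\tag{14}$$
where $\tau_\theta(t)=\theta^{1/N}(\sin\theta t/\sin t)^{n/N}\ge\theta$. The functional on the left, computed from the absolutely continuous part of a measure, is weakly upper semicontinuous [St]. It is at most $m(Z)^{1/N}$ for a probability measure concentrated on $Z$.

We need the Hall–Strassen theorem [Str] in the following form. Let $\mathcal R\subset X\times X$ be closed, and let $\nu,m'$ be finite measures. Suppose $\nu(G)\le m'(\mathcal R^{-1}G)$ for every compact $G$, where $\mathcal R^{-1}G=\{x:(x,y)\in\mathcal R\text{ for some }y\in G\}$. Then some measure on $\mathcal R$ has second marginal $\nu$ and first marginal at most $m'$. This follows from the equal-mass version by adding one target point related to every $x$.

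### Shadows

Fix a nonempty compact set $A$. Write $x\preceq y$ if $d_A(y)=d_A(x)+d(x,y)$. This relation is closed and transitive. An *$A$-shadow* is a compact set $Y$ such that $x\preceq y\in Y$ implies $x\in Y$. For compact $G$, let $G^\downarrow=\{x:x\preceq y\text{ for some }y\in G\}$, which is a shadow.

**Lemma 9.** For every shadow $Y$, the measure $(d_A)_\#(m|_Y)$ has a right-continuous density $S_Y$ on $(0,\infty)$, and $S_Y(t)/t^n$ is nonincreasing.

*Proof.* Call this measure $\vartheta$. Take a compact $I\subset(0,\infty)$ such that $Z=Y\cap\{d_A\in I\}$ has positive measure. Let $\mu_0$ be uniform on $Z$, and let $\mu_1$ be its image under a Borel nearest-point map to $A$. Every optimal coupling of these measures has $d(x,y)=d_A(x)$. Thus, for $0<\lambda<1$, every intermediate measure at time $1-\lambda$ is concentrated on $Y\cap\{d_A\in\lambda I\}$.

Approximate $\mu_1$ by absolutely continuous measures, apply (14) without its last term, and pass to the limit by compactness. We obtain $\vartheta(\lambda I)\ge\lambda^N\vartheta(I)$.

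In the variable $\log t$, the measure $t^{-N}\vartheta$ therefore has nonpositive distributional derivative. So it has a nonincreasing density, which proves the lemma. ∎

In particular, positive level sets of $d_A$ are null. For $0<s<t$ with $S_X(t)>0$, let $k(s,t)$ be the largest $k$ such that
$$S_Y(s)\ge k^nS_Y(t)\quad\text{for every shadow }Y.$$
Then $s/t\le k(s,t)<\infty$, and $k(s,t)\ge k(s,r)k(r,t)$ for $s<r<t$.

**Lemma 10.** If $0<s<r<t$ and $S_X(t)>0$, then
$$k(r,t)\sin(t-s)\ge k(s,t)\sin(t-r)+\sin(r-s).$$

*Proof.* Put $k=k(s,t)$ and
$$\theta=\frac{r-s}{t-s},\quad\sigma_0=\frac{\sin(t-r)}{\sin(t-s)},\quad\sigma_1=\frac{\sin(r-s)}{\sin(t-s)},\quad\omega=\frac{\theta\sigma_0k}{(1-\theta)\sigma_1}.$$
For small $\eta>0$, let $\ell$ be the increasing affine map from $[t,t+\eta]$ onto $[s-\omega\eta,s]$. By Lemma 9, there are constants $c_\eta\to\omega k^n$ such that
$$m(Y'\cap\{d_A\in\ell(I)\})\ge c_\eta\,m(Y'\cap\{d_A\in I\})\tag{15}$$
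for every shadow $Y'$ and every interval $I\subset[t,t+\eta]$.

Fix a shadow $Y$ with $S_Y(t)>0$. Put $Z=Y\cap\{t\le d_A\le t+\eta\}$ and
$$\mathcal R=\{(x,y):y\in Z,\ x\preceq y,\ d_A(x)=\ell(d_A(y))\}.$$
Let $G\subset Z$ be compact. Divide $[t,t+\eta]$ into $j$ equal closed intervals $I$. Apply (15) to each $(G\cap\{d_A\in I\})^\downarrow$ and sum. This shows that
$$\{x:\ x\preceq y\text{ and }|d_A(x)-\ell(d_A(y))|\le\omega\eta/j\text{ for some }y\in G\}$$
has measure at least $c_\eta m(G)$. These compact sets decrease to $\mathcal R^{-1}G$. Hence $m(\mathcal R^{-1}G)\ge c_\eta m(G)$.

By Hall–Strassen, $\mathcal R$ carries a coupling of probability measures
$$\mu_0\le\frac m{c_\eta m(Z)},\qquad\mu_1=\frac{m|_Z}{m(Z)}.$$
Its quadratic cost equals the optimal cost on the line between $(d_A)_\#\mu_0$ and $(d_A)_\#\mu_1$. Since $d_A$ is 1-Lipschitz, the coupling is optimal. Since the optimal plan on the line is unique, *every* optimal coupling of $\mu_0,\mu_1$ is concentrated on $\mathcal R$. This is why branching causes no difficulty.

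At time $\theta_\eta=(r-s+\omega\eta)/(t-s+\omega\eta)$, the geodesic in (14) is therefore concentrated on
$$Y\cap\big\{r\le d_A\le r+((1-\theta_\eta)\omega+\theta_\eta)\eta\big\}.$$
Divide (14) by $m(Z)^{1/N}$ and let $\eta\to0$:
$$\Big(((1-\theta)\omega+\theta)\frac{S_Y(r)}{S_Y(t)}\Big)^{1/N}\ge((1-\theta)\omega)^{1/N}(\sigma_0k)^{n/N}+\theta^{1/N}\sigma_1^{n/N}.$$
By the choice of $\omega$, the right side equals $((1-\theta)\omega+\theta)^{1/N}(\sigma_0k+\sigma_1)^{n/N}$. Thus $S_Y(r)\ge(\sigma_0k+\sigma_1)^nS_Y(t)$. ∎

### The extremal pair

Fix $0<r\le\operatorname{diam}X$. Among pairs of nonempty compact sets $A,B$ with $d(A,B)\ge r$, maximize $\alpha+\beta$, where
$$m(A)=\mathsf F(\alpha),\qquad m(B)=\mathsf F(\beta).$$
A maximizer exists by Hausdorff compactness and upper semicontinuity of $m$. It suffices to prove
$$\alpha+\beta\le\pi-r.\tag{16}$$
Indeed, Theorem C(2) then follows by comparison with the pair formed by the closure of the given set and the complement of its $r$-neighbourhood. If that complement is empty, there is nothing to prove.

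If $\alpha=0$ or $\beta=0$, then (16) follows from the Bishop–Gromov bound $m(B_r(x))\ge\mathsf F(r)$. So assume $\alpha,\beta>0$, and put $k_*=\sin\alpha/\sin\beta$. Maximality gives $m(B)=m(d_A\ge r)$, and hence $S_X(r)>0$.

**Lemma 11.** For $0<s<r$, we have $k(s,r)\ge(1-s/r)k_*$.

*Proof.* Let $Y$ be a shadow with $S_Y(r)>0$, and put $G=Y\cap\{d_A\ge r\}$. Replace $Y$ by $G^\downarrow\subset Y$, which leaves $S_Y(r)$ unchanged. Set
$$Z_\eta=Y\cap\{r-\eta\le d_A\le r\},\qquad A_\eta=A\cap\{d_G\le r+\eta\}.$$
Lemma 9 gives $m(Z_\eta)\ge(1-o(1))\eta S_Y(r)$ as $\eta\to0$.

Each $z\in Z_\eta$ satisfies $z\preceq y$ for some $y\in G$. A geodesic from $z$ to $y$ meets $G$ at level $r$, so $d_G(z)\le\eta$. Thus if we add $Z_\eta$ to $B$, the points that must be removed from $A$ to keep the distance at least $r$ all lie in $A_\eta$. Unless $A_\eta=A$, maximality gives
$$\mathsf F^{-1}\big(m(A)-m(A_\eta)\big)+\mathsf F^{-1}\big(m(B)+m(Z_\eta)\big)\le\alpha+\beta.$$
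Since $\mathsf F'(\alpha)/\mathsf F'(\beta)=k_*^n$, in either case
$$\liminf_{\eta\to0}m(A_\eta)/\eta\ge k_*^nS_Y(r).\tag{17}$$

Now use $d_G$ in place of $d_A$, and let $Y_\eta$ be the $G$-shadow generated by $A_\eta$. On $A_\eta$ we have $r\le d_G\le r+\eta$. By Lemma 9, for each compact interval $I\subset(0,r)$,
$$m(Y_\eta\cap\{d_G\in I\})\ge\frac{m(A_\eta)}\eta\int_I\Big(\frac t{r+\eta}\Big)^ndt.$$
The sets $Y_\eta$ decrease as $\eta\downarrow0$. A point $x$ in their intersection satisfies $d_A(x)+d_G(x)\le r$. As $d(A,G)\ge r$, equality holds, and $x\preceq y$ for a nearest point $y\in G$. Hence $x\in Y$ and $d_A(x)=r-d_G(x)$.

Letting $\eta\to0$ and using (17), we obtain $S_Y(s)\ge(1-s/r)^nk_*^nS_Y(r)$ for a.e. $s$. Right-continuity gives it for all $s\in(0,r)$. ∎

*Proof of Theorem C(2).* Write $S=S_X$ and
$$j(t)=\frac{k_*\sin(r-t)+\sin t}{\sin r}.$$
For $0<t<r$, apply Lemma 10 to $s<t<r$, use Lemma 11, and let $s\to0$. This gives
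$$S(t)\ge j(t)^nS(r).$$
For $t>r$ with $S(t)>0$, insert $k(s,t)\ge k(s,r)k(r,t)$ into Lemma 10 and again let $s\to0$. This gives $k(r,t)j(t)\ge1$. Hence $j(t)>0$ and
$$S(t)\le j(t)^nS(r).$$

There is a unique pair $\alpha',\beta'>0$ with $\alpha'+\beta'=\pi-r$ and $\sin\alpha'=k_*\sin\beta'$. For this pair, $j(t)=\sin(\alpha'+t)/\sin\beta'$. Put
$$M=1-\mathsf F(\alpha)-\mathsf F(\beta)=\int_0^rS\,dt>0,\qquad M'=1-\mathsf F(\alpha')-\mathsf F(\beta').$$
Integrating the two bounds for $S$ gives $\mathsf F(\beta)/M\le\mathsf F(\beta')/M'$. Exchanging $A$ and $B$ gives $\mathsf F(\alpha)/M\le\mathsf F(\alpha')/M'$. Adding these shows $M\ge M'$, that is,
$$\mathsf F(\alpha)+\mathsf F(\beta)\le\mathsf F(\alpha')+\mathsf F(\beta').\tag{18}$$

Since $M>0$, both pairs lie on the curve
$$\{(a,b):a,b>0,\ a+b<\pi,\ \sin a=k_*\sin b\}.$$
By symmetry assume $k_*\le1$. If $k_*=1$, the curve is $a=b$. If $k_*<1$, it is $a=\arcsin(k_*\sin b)$, with $|da/db|<1$ and $\mathsf F'(a)<\mathsf F'(b)$. In both cases $a+b$ and $\mathsf F(a)+\mathsf F(b)$ increase strictly with $b$. Therefore (18) implies $\alpha+\beta\le\alpha'+\beta'=\pi-r$, which is (16). ∎
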